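\documentclass[12pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cf}{\textit{cf.\ }}

\begin{document}

\title{A nearly linear bound for systems of\\ quadratic forms over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\footnotetext{2020 \textit{Mathematics Subject Classification}.
 Primary: 11E08; Secondary: 11D79, 11D88.}

\begin{abstract}
We prove that $r$ quadratic forms in more than
$144 r \lceil \log_2 r \rceil +58r$ variables
over any non-archimedean local field
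have a non-trivial common zero.
\end{abstract}

\section{Introduction}
Let $K$ be a non-archimedean local field
whose residue field $k$ has $q$ elements.
For a positive integer $r$,
we write $\beta(r,K)$ for the largest $n$ such that
there are $r$ quadratic forms in $n$ variables over $K$
with no non-trivial common zero.
Norm forms of the quaternion division algebra
in disjoint sets of variables give $\beta(r,K) \geq 4r$,
and a conjecture of Artin predicts that equality holds.
For $p$-adic fields,
equality is classical if $r=1$,
and is due to Demyanov \cite{Dem} if $r=2$.
For fixed $r$, it holds over $\mathbb{Q}_p$
for all large $p$ by Ax--Kochen \cite{AK},
and Heath-Brown \cite{HBsys} proved it whenever $q \geq (2r)^r$.

For a fixed $p$-adic field,
even the exponent of growth of $\beta(r,K)$ in $r$
has been an open problem.
Schmidt \cite{Sch} and Leep \cite{Leep}
gave upper bounds which are quadratic in $r$,
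and Martin \cite{Mar} obtained $\beta(r,K) \leq 2r^2+2$.
The later refinements known to us,
such as those in \cite{HBforms},
keep the leading term $2r^2$.
See \cite{Die} for recent work on
the analogous question for cubic forms.

In this paper, we show that
\[
 \beta(r,K) \leq 144 r \lceil \log_2 r \rceil +58r
\]
for every $r$ and every $K$ (Theorem \ref{main}).
Dyadic fields are included,
and there is no condition on $q$ or on the ramification.
In particular, we have
\[
 \lim_{r \to \infty} \frac{\log \beta(r,K)}{\log r} =1
\]
uniformly in $K$,
which is the exponent predicted by Artin.
We do not obtain a bound that is linear in $r$.

We deduce this result from a version of
Warning's second theorem \cite{War} for an arbitrary modulus.
Over $\mathbb{Z}$, it says that
a soluble system of $r$ congruences of degree at most two
in $n$ variables modulo $D$
has at least
\[
 D^{\,n-r(72 \lceil \log_2 r \rceil +29)}
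\]
solutions (Corollary \ref{modD}).
The point is that the exponent is independent of $D$.
In the versions modulo $p^N$ given by
the polynomial method (\cf \cite{CFS}),
each congruence contributes a weight
that is exponential in $N$,
so they do not lead to $p$-adic zeros.

The outline of the proof is the traditional one.
By changing lattices as in
Birch--Lewis--Murphy \cite{BLM} and Schmidt \cite{Sch},
we reach a system over $k$ in which
no large subsystem vanishes on a subspace of small codimension.
Following Heath-Brown \cite{HBsys},
we then count its non-singular zeros by quadratic Gauss sums.
This requires a bound for the number of
linear combinations of the forms having a given rank.
In \cite{HBsys}, the bound comes from
the dimension and the degree of a determinantal variety,
and the degree forces $q$ to be large.

Our new ingredient is a bound for this number
which is effective for every $q$ (Theorem \ref{count}).
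We compare a random form of small rank with
independent copies of it.
Its expected rank is halved on restriction either to
the common radical of the copies,
or to the radical of the sum of all these forms.
The first subspace carries no information about the form,
and the second carries little.
The resulting estimate is an analogue for ranks of
Karger's bound for the number of small cuts of a graph
(\cf \cite{KS}),
and of its extension to linear codes by
Khanna--Putterman--Sudan \cite{KPS},
which corresponds to diagonal forms.
We also mention that Maynard \cite{May}
replaced a quadratic dependence on the number of polynomials
by a linear one in the problem of
simultaneous small fractional parts.
His argument, like ours, uses a dichotomy between
a Fourier estimate and
the existence of many relations at once.

The paper is organized as follows.
In Section \ref{sec:ent},
we recall the facts on entropy that we need.
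In Section \ref{sec:rank},
we count the forms of small rank in a stable system.
In Section \ref{sec:res},
we show that a stable system has many non-singular zeros over $k$.
In Section \ref{sec:loc},
we prove the results on congruences and on $\beta(r,K)$.

\subsection*{Notation}
We write $\mathcal{O}$ for the valuation ring of $K$
and $\mathfrak{p}=(\varpi)$ for its maximal ideal.
A bar denotes reduction modulo $\mathfrak{p}$.
Let $\vol$ be the Haar measure on $\mathcal{O}^n$ of total mass one.
Vector spaces over $k$ are finite-dimensional.
The radical and the rank of a symmetric bilinear form $B$
are denoted by $\Rad B$ and $\rk B$.
For a subspace $U$,
we write $B|_U$ for the restriction of $B$ to $U \times U$.
Throughout, we fix a positive integer $r$ and put
\[
 m=\lceil \log_2 r \rceil, \qquad
 c_r =24m+7, \qquad
 e_r =3c_r+8=72m+29.
\]

\section{Entropy}\label{sec:ent}
All random variables take values in finite sets,
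and $\E$ denotes expectation.
When we assert that a random variable exists,
we allow the probability space to be enlarged.
In other words, we specify its joint law with
the random variables already given.
We condition only on events of positive probability.

\subsubsection*{Definition of $H(X)$ and $H(X \mid Y)$}

We measure entropy to the base $q$. Thus
\[
 H(X)=-\sum_x \Pr(X=x) \log_q \Pr(X=x), \qquad
 H(X \mid Y)=H(X,Y)-H(Y).
\]
The number $H(X \mid Y)$ is the average over $y$ of
the entropy of the law of $X$ given $Y=y$.
It is a continuous function of the law of $(X,Y)$.
We use the following standard facts
(\cf \cite[Chapter 2]{CT}).
\begin{itemize}
\item
If $X$ takes values in a $k$-vector space $W$,
then $H(X) \leq \dim W$.
\item
If $Y'$ is a function of $Y$,
then $H(X \mid Y') \geq H(X \mid Y)$.
If $X$ and $Y$ are independent,
then $H(X \mid Y)=H(X)$.
\item
We have
$H(X_1,\ldots,X_s \mid Y) \leq \sum_{i=1}^s H(X_i \mid Y)$.
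\end{itemize}

The next inequality is familiar from
the entropy theory of random walks (\cf \cite{KV}).

\begin{lem}\label{sum}
Let $X_1,\ldots,X_s$ be independent and identically distributed
random elements of a $k$-vector space $W$,
and put $Y=X_1+\cdots+X_s$.
Then we have
\[
 H(X_1)-H(X_1 \mid Y) \leq \frac{\dim W}{s}.
\]
\end{lem}
\begin{proof}
The pairs $(X_i,Y)$ all have the same law,
and $Y$ is a function of $(X_1,\ldots,X_s)$.
Hence we have
\begin{align*}
 sH(X_1)=H(X_1,\ldots,X_s)
 &=H(Y)+H(X_1,\ldots,X_s \mid Y) \\
 &\leq \dim W +sH(X_1 \mid Y). \qedhere
\end{align*}
\end{proof}

\section{Forms of small rank}\label{sec:rank}

\subsubsection*{Definition of $\rk_U$, $W(U)$ and stability}

Let $V$ and $W$ be $k$-vector spaces.
By a system on $V$ indexed by $W$,
we mean a linear map $\lambda \mapsto B_{\lambda}$
from $W$ to the space of symmetric bilinear forms on $V$.
We fix such a system in this section.
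For $\lambda \in W$ and a subspace $U \subset V$, we put
\[
 \rk_U (\lambda)=\rk (B_{\lambda}|_U), \qquad
 \rk (\lambda)=\rk_V (\lambda), \qquad
 W(U)=\{ \lambda \in W \mid B_{\lambda}|_U =0 \}.
\]
Then $W(U)$ is a subspace of $W$.
For a real number $\kappa>0$,
we say that the system is $\kappa$-stable if
\[
 \codim U \geq \kappa \dim W(U)
\]
for every subspace $U \subset V$.
Taking $U=\Rad B_{\lambda}$,
we see that a $\kappa$-stable system satisfies
\begin{equation}\label{minrank}
 \rk (\lambda) \geq \kappa \quad
 \textrm{for $\lambda \in W \setminus \{0\}$.}
\end{equation}

\subsection{Random isotropic subspace}
No stability is assumed in this subsection.

\begin{lem}\label{orth}
Let $B_1,\ldots,B_s$ be symmetric bilinear forms on
a $k$-vector space $U$. We put
\[
 U^+ =\Rad (B_1+\cdots+B_s), \qquad
 U^- =\bigcap_{i=2}^s \Rad B_i,
\]
where $U^-=U$ if $s=1$.
Then we have $\dim (U/U^{\pm}) \leq \sum_{i=1}^s \rk B_i$ and
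\[
 \rk (B_1|_{U^+}) +\rk (B_1|_{U^-}) \leq \rk B_1.
\]
\end{lem}
\begin{proof}
The first assertion is clear.
For $x \in U^+$ and $y \in U^-$, we have
\[
 B_1(x,y)=(B_1+\cdots+B_s)(x,y)-\sum_{i=2}^s B_i(x,y)=0.
\]
We take a complement $N^{\pm}$ of
$\Rad (B_1|_{U^{\pm}})$ in $U^{\pm}$.
Then $N^+$ and $N^-$ are non-degenerate and
orthogonal to each other with respect to $B_1$.
Hence their sum is direct and non-degenerate,
so that $\dim N^+ +\dim N^- \leq \rk B_1$.
\end{proof}

\begin{lem}\label{half}
Let $X$ be a random element of $W$,
let $U \subset V$ be a fixed subspace,
and let $s$ be a positive integer.
Then there is a random subspace $U' \subset U$ such that
\begin{align*}
 \E \rk_{U'}(X) &\leq \tfrac{1}{2}\, \E \rk_U (X), \\
 \E \dim (U/U') &\leq s\, \E \rk_U (X), \\
 H(X)-H(X \mid U') &\leq s^{-1} \dim W.
\end{align*}
\end{lem}
\begin{proof}
We take independent random elements $X_1=X,X_2,\ldots,X_s$
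with the same law.
Applying Lemma \ref{orth} to the forms $B_{X_i}|_U$,
we obtain random subspaces $U^+$ and $U^-$ of $U$.
Both of them satisfy the second inequality.

They also satisfy the third inequality.
Indeed, $U^-$ is independent of $X$,
so $H(X \mid U^-)=H(X)$.
The subspace $U^+$ is a function of $Y=X_1+\cdots+X_s$,
so $H(X \mid U^+) \geq H(X \mid Y)$
and Lemma \ref{sum} applies.

Finally, we have
\[
 \E \rk_{U^+}(X) +\E \rk_{U^-}(X) \leq \E \rk_U (X)
\]
by Lemma \ref{orth}.
Hence one of the two random variables $U^+$ and $U^-$
satisfies the first inequality, and we take it as $U'$.
\end{proof}

\begin{prop}\label{iso}
Let $X$ be a random element of $W$,
and let $s$ be a positive integer.
Then there is a random subspace $U \subset V$ such that
$X \in W(U)$ with probability one and
\[
 \E \codim U \leq 3s\, \E \rk (X), \qquad
 H(X)-H(X \mid U) \leq \frac{4 \dim W}{s}.
\]
\end{prop}
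\begin{proof}
We put $\rho=\E \rk (X)$ and
$s_i=2^{\lfloor i/2 \rfloor} s$ for $i \geq 0$.
Note that
\begin{equation}\label{series}
 \sum_{i \geq 0} 2^{-i} s_i =3s, \qquad
 \sum_{i \geq 0} \frac{1}{s_i} =\frac{4}{s}.
\end{equation}

We define random subspaces $V=U_0 \supset U_1 \supset \cdots$
inductively.
Assume that $U_i$ is given.
For each value $u$ of $U_i$,
we apply Lemma \ref{half} to
the law of $X$ given $U_i=u$,
the subspace $u$ and the integer $s_i$.
We use the result as
the law of $(X,U_{i+1})$ given $U_i=u$.
Averaging over $u$, we obtain
\[
 \E \rk_{U_{i+1}}(X) \leq \tfrac{1}{2}\, \E \rk_{U_i}(X), \qquad
 \E \dim (U_i/U_{i+1}) \leq s_i\, \E \rk_{U_i}(X)
\]
and
\[
 H(X \mid U_i)-H(X \mid U_{i+1})
 \leq H(X \mid U_i)-H(X \mid U_i,U_{i+1})
 \leq \frac{\dim W}{s_i}.
\]
By \eqref{series}, it follows that
\[
 \E \rk_{U_i}(X) \leq 2^{-i} \rho, \qquad
 \E \codim U_i \leq 3s\rho, \qquad
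 H(X)-H(X \mid U_i) \leq \frac{4 \dim W}{s}
\]
for every $i$.

The laws of the pairs $(X,U_i)$ are
probability measures on one fixed finite set,
and they have the same first marginal.
Hence a subsequence converges to the law of a pair $(X,U)$.
By continuity, $U$ satisfies the two required inequalities
and $\E \rk_U (X)=0$.
The last equality means that $X \in W(U)$ with probability one.
\end{proof}

\subsection{Counting in a stable system}

\begin{prop}\label{entrank}
Assume that the system is $\kappa$-stable and $\dim W \leq r$.
Then every random element $X$ of $W \setminus \{0\}$ satisfies
\[
 H(X) \leq \frac{c_r}{\kappa}\, \E \rk (X).
\]
\end{prop}
\begin{proof}
We put $\rho=\E \rk (X)$.
Then $\rho \geq \kappa$ by \eqref{minrank}.
We construct random subspaces $T_m,T_{m-1},\ldots,T_0$ of $V$,
not necessarily nested,
such that $X \in W(T_i)$ with probability one and
\begin{equation}\label{codimT}
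 \E \codim T_i \leq 3 \cdot 2^i \rho.
\end{equation}
By stability, \eqref{codimT} implies
\begin{equation}\label{dimWT}
 \E \dim W(T_i) \leq \frac{3 \cdot 2^i \rho}{\kappa}.
\end{equation}

We obtain $T_m$ from Proposition \ref{iso} with $s=2^m$.
Since $\dim W \leq 2^m$, we have
\begin{equation}\label{first}
 H(X)-H(X \mid T_m) \leq 4 \leq \frac{4\rho}{\kappa}.
\end{equation}

Assume that $0 \leq i<m$ and $T_{i+1}$ is given.
For each value $t$ of $T_{i+1}$,
the law of $X$ given $T_{i+1}=t$ is supported on $W(t)$.
We apply Proposition \ref{iso} with $s=2^i$ to this law and to
the system $(B_{\lambda})_{\lambda \in W(t)}$
on the whole space $V$.
This defines $T_i$.
Averaging over $t$, we obtain \eqref{codimT} and
\begin{equation}\label{middle}
\begin{split}
 H(X \mid T_{i+1})-H(X \mid T_i)
 &\leq H(X \mid T_{i+1})-H(X \mid T_{i+1},T_i) \\
 &\leq \frac{4\, \E \dim W(T_{i+1})}{2^i}
 \leq \frac{24\rho}{\kappa},
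\end{split}
\end{equation}
where the last inequality is \eqref{dimWT} for $T_{i+1}$.

Finally, since $X \in W(T_0)$, we have
\begin{equation}\label{last}
 H(X \mid T_0) \leq \E \dim W(T_0) \leq \frac{3\rho}{\kappa}.
\end{equation}
Adding \eqref{first}, \eqref{last} and
the $m$ inequalities \eqref{middle},
we obtain $H(X) \leq (24m+7)\rho/\kappa$.
\end{proof}

\begin{thm}\label{count}
Assume that the system is $\kappa$-stable and $\dim W \leq r$.
Then we have
\[
 \sum_{\lambda \in W \setminus \{0\}}
 q^{-c_r \rk (\lambda)/\kappa} \leq 1.
\]
\end{thm}
\begin{proof}
We may assume that $W \neq 0$.
Let $S$ be the sum in question.
We take a random element $X$ of $W \setminus \{0\}$ with
$\Pr(X=\lambda)=S^{-1} q^{-c_r \rk (\lambda)/\kappa}$.
Then
\[
 H(X)=\log_q S +\frac{c_r}{\kappa}\, \E \rk (X).
\]
Hence $\log_q S \leq 0$ by Proposition \ref{entrank}.
\end{proof}

\begin{rem}
For fixed $q$,
the order of growth of $c_r$ in Theorem \ref{count} is optimal.
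Let $\kappa$ be a positive integer,
and consider the system spanned by $r$ forms of rank $2\kappa$
in disjoint sets of variables.
A subspace of $W=k^r$ of dimension $j$
contains a vector with at least $j$ non-zero coordinates.
The corresponding form has rank at least $2\kappa j$,
so it does not vanish on a subspace of codimension less than $\kappa j$.
Hence the system is $\kappa$-stable.
It contains $r$ forms of rank $2\kappa$,
so $c_r$ cannot be replaced by
a number smaller than $(\log_q r)/2$.
\end{rem}

\section{Zeros over residue field}\label{sec:res}

\subsubsection*{Definition of $P_{\lambda}$, $B_{\lambda}$ and $C_{\lambda}$}

Let $1 \leq a \leq r$, and let
$P_1,\ldots,P_a \in k[x_1,\ldots,x_n]$
be polynomials of degree at most two.
We put $V=k^n$ and $W=k^a$.
For $\lambda \in W$, we put
$P_{\lambda}=\sum_{i=1}^a \lambda_i P_i$ and
\[
 B_{\lambda}(x,y)=
 P_{\lambda}(x+y)-P_{\lambda}(x)-P_{\lambda}(y)+P_{\lambda}(0).
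\]
We call $(B_{\lambda})_{\lambda \in W}$
the polar system of $P_1,\ldots,P_a$.
Let $C_{\lambda} \subset V$ be the set of points
at which the differential of $P_{\lambda}$ vanishes.
Since
$dP_{\lambda}(x)=B_{\lambda}(x,\cdot)+dP_{\lambda}(0)$,
the set $C_{\lambda}$ is empty or a coset of $\Rad B_{\lambda}$.
A common zero $x \in V$ of $P_1,\ldots,P_a$ is called non-singular if
$dP_1(x),\ldots,dP_a(x)$ are linearly independent,
that is, if $x \notin C_{\lambda}$ for every $\lambda \neq 0$.

We fix a non-trivial character $\psi \colon k \to \mathbb{C}^{\times}$.
The following standard estimate holds in every characteristic.

\begin{lem}\label{gauss}
Let $A$ be a coset of a subspace $U \subset V$.
Then we have
\[
 \biggl\lvert \sum_{x \in A} \psi (P_{\lambda}(x)) \biggr\rvert
 \leq \lvert A \rvert \, q^{-\rk_U (\lambda)/2}
\]
for $\lambda \in W$.
\end{lem}
\begin{proof}
The square of the left hand side equals
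\[
 \sum_{y \in U} \psi \bigl( P_{\lambda}(y)-P_{\lambda}(0) \bigr)
 \sum_{x \in A} \psi (B_{\lambda}(x,y)).
\]
The inner sum vanishes unless $y \in \Rad (B_{\lambda}|_U)$,
and there are $\lvert A \rvert q^{-\rk_U (\lambda)}$ such $y$.
\end{proof}

\begin{prop}\label{nonsing}
If the polar system is $(3c_r+6)$-stable,
then $P_1,\ldots,P_a$ have at least $q^{n-a}/4$
non-singular common zeros in $k^n$.
\end{prop}
\begin{proof}
We put $\kappa=3c_r+6$ and
\[
 Z=\sum_{\lambda \in W \setminus \{0\}} q^{-\rk (\lambda)/3}.
\]
Since $1/3=c_r/\kappa+2/\kappa$,
Theorem \ref{count} and \eqref{minrank} give
$Z \leq q^{-2} \leq 1/4$.

For a subset $A \subset V$,
let $N(A)$ be the number of common zeros in $A$.
Then
\[
 N(A)=q^{-a} \sum_{\lambda \in W} \sum_{x \in A} \psi (P_{\lambda}(x)).
\]
By Lemma \ref{gauss}, we have
\begin{equation}\label{all}
 N(V) \geq q^{n-a}
 \Bigl( 1-\sum_{\lambda \neq 0} q^{-\rk (\lambda)/2} \Bigr)
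 \geq q^{n-a}(1-Z).
\end{equation}

Let $\mu \in W \setminus \{0\}$ and $U=\Rad B_{\mu}$.
Restriction to a hyperplane lowers
the rank of a bilinear form by at most two.
Hence we have
\[
 \frac{\rk_U (\lambda)}{2} \geq \frac{\rk_U (\lambda)}{3}
 \geq \frac{\rk (\lambda)-2\rk (\mu)}{3}
\]
for $\lambda \in W$.
Using Lemma \ref{gauss} again, we obtain
\begin{equation}\label{sing}
 N(C_{\mu}) \leq
 q^{n-\rk (\mu)-a} \sum_{\lambda \in W}
 q^{-(\rk (\lambda)-2\rk (\mu))/3}
 =q^{n-a} q^{-\rk (\mu)/3} (1+Z).
\end{equation}
By \eqref{all} and \eqref{sing},
the number of non-singular common zeros is at least
\[
 q^{n-a} \bigl( 1-Z-Z(1+Z) \bigr) \geq \frac{7}{16}\, q^{n-a}. \qedhere
\]
\end{proof}

\section{Zeros over local field}\label{sec:loc}
In Subsection \ref{ssec:cong},
we bound the volume of the set of solutions of
a system of quadratic congruences from below.
In Subsection \ref{ssec:forms},
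we compare this bound with
the volume available to an anisotropic system.

\subsection{Quadratic congruences}\label{ssec:cong}
By a quadratic map $P \colon \mathcal{O}^n \to \mathcal{O}^r$,
we mean an $r$-tuple $(P_1,\ldots,P_r)$ of polynomials
of degree at most two in $\mathcal{O}[x_1,\ldots,x_n]$.

\begin{thm}\label{density}
Let $P \colon \mathcal{O}^n \to \mathcal{O}^r$ be a quadratic map,
and let $M \subset \mathcal{O}^r$ be
an $\mathcal{O}$-submodule of index $q^l$.
If $P^{-1}(M)$ is not empty, then we have
\[
 \vol \bigl( P^{-1}(M) \bigr) \geq q^{-e_r l}.
\]
\end{thm}
\begin{proof}
We argue by induction on $l$.
The case $l=0$ is trivial, so we assume that $l \geq 1$.
Replacing $P(x)$ by $P(x_0+x)-P(x_0)$ with $x_0 \in P^{-1}(M)$,
we may assume that $P(0)=0$.
After changing the basis of $\mathcal{O}^r$,
we may also assume that
\[
 M=\mathfrak{p}^{l_1} \oplus \cdots \oplus \mathfrak{p}^{l_a}
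 \oplus \mathcal{O}^{r-a},
\]
where $1 \leq a \leq r$, $l_i \geq 1$ and $l_1+\cdots+l_a=l$.
We apply the notation of Section \ref{sec:res} to
$\bar{P}_1,\ldots,\bar{P}_a$.

First, suppose that their polar system is $(3c_r+6)$-stable.
Let $z \in \mathcal{O}^n$ lift a non-singular common zero of
$\bar{P}_1,\ldots,\bar{P}_a$. We put
\[
 F_i(y)=\varpi^{-1} P_i(z+\varpi y) \in \mathcal{O}[y_1,\ldots,y_n]
\]
for $1 \leq i \leq a$.
The reductions $\bar{F}_i$ have degree one,
and their linear parts are linearly independent.
Adding $n-a$ suitable coordinate functions,
we obtain a polynomial map $F \colon \mathcal{O}^n \to \mathcal{O}^n$
whose reduction is an invertible affine map.
Such a map is an isometry for the maximum norm.
Hence it induces a bijection of $(\mathcal{O}/\mathfrak{p}^N)^n$
for every $N$, and preserves $\vol$.
Now $P(z+\varpi y) \in M$ if and only if
$F_i(y) \in \mathfrak{p}^{l_i-1}$ for $1 \leq i \leq a$.
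Therefore
\[
 \vol \bigl( P^{-1}(M) \cap (z+\varpi \mathcal{O}^n) \bigr)
 =q^{-n} q^{a-l}.
\]
Summing over the zeros given by Proposition \ref{nonsing}, we obtain
\[
 \vol \bigl( P^{-1}(M) \bigr) \geq \frac{q^{-l}}{4}
 \geq q^{-3l} \geq q^{-e_r l}.
\]

Next, suppose that the polar system is not $(3c_r+6)$-stable.
Then there is a subspace $U \subset k^n$ such that
\[
 \codim U <(3c_r+6)j, \qquad j=\dim W(U).
\]
In particular, $j \geq 1$.
For $\lambda \in W(U)$,
the restriction of $\bar{P}_{\lambda}$ to $U$
has zero constant term and zero polar form.
If $q$ is odd, it is a linear form.
If $q$ is even, its quadratic part has no cross terms,
and so it is the square of a linear form because $k$ is perfect.
In both cases, the restriction lies in
an ideal generated by two linear forms.
Letting $\lambda$ run through a basis of $W(U)$,
we find a subspace $U_1 \subset U$ with
\begin{equation}\label{cost}
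 \codim U_1 \leq \codim U +2j \leq e_r j,
\end{equation}
on which $\bar{P}_{\lambda}$ restricts to the zero polynomial
for every $\lambda \in W(U)$.

We put
\[
 L_1=\{ x \in \mathcal{O}^n \mid \bar{x} \in U_1 \}, \qquad
 M_1=\Bigl\{ w \in \mathcal{O}^r \Bigm|
 \sum_{i=1}^a \lambda_i \bar{w}_i=0 \
 \textrm{for all $\lambda \in W(U)$} \Bigr\}.
\]
Then $M \subset M_1$ and $[M_1:M]=q^{l-j}$.
We choose isomorphisms of $\mathcal{O}$-modules
$g \colon \mathcal{O}^n \to L_1$ and
$h \colon M_1 \to \mathcal{O}^r$.
Regarded as a matrix, $g$ has a reduction $\bar{g}$ with image $U_1$.
Hence $\bar{P}_{\lambda} \circ \bar{g}$ is the zero polynomial
for $\lambda \in W(U)$.
This means that the coefficient of every monomial in $P \circ g$,
which is a vector in $\mathcal{O}^r$, lies in $M_1$.
Therefore $P'=h \circ P \circ g$ is a quadratic map
$\mathcal{O}^n \to \mathcal{O}^r$, and $P'(0)=0$.
By \eqref{cost} and
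the induction hypothesis for $P'$ and $h(M)$, we have
\[
 \vol \bigl( P^{-1}(M) \bigr)
 \geq \vol (L_1) \vol \bigl( P'^{-1}(h(M)) \bigr)
 \geq q^{-e_r j} q^{-e_r (l-j)} =q^{-e_r l}. \qedhere
\]
\end{proof}

\begin{cor}\label{modD}
Let $D$ be a positive integer, and let
$P_1,\ldots,P_r \in \mathbb{Z}[x_1,\ldots,x_n]$
have degree at most two.
If the congruences
\[
 P_1(x) \equiv \cdots \equiv P_r(x) \equiv 0 \pmod{D}
\]
have a solution,
then they have at least $D^{n-re_r}$ solutions in
$(\mathbb{Z}/D\mathbb{Z})^n$.
\end{cor}
\begin{proof}
By the Chinese remainder theorem,
we may assume that $D=p^N$ for a prime number $p$.
Then we apply Theorem \ref{density} with
$K=\mathbb{Q}_p$ and $M=p^N \mathbb{Z}_p^r$.
\end{proof}

\subsection{Quadratic forms}\label{ssec:forms}

\begin{thm}\label{main}
Let $K$ be a non-archimedean local field, and let
$Q_1,\ldots,Q_r$ be quadratic forms in $n$ variables over $K$.
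If
\[
 n>144 r \lceil \log_2 r \rceil +58r,
\]
then they have a non-trivial common zero in $K^n$.
\end{thm}
\begin{proof}
After scaling the forms, we may assume that
$Q=(Q_1,\ldots,Q_r)$ is a quadratic map
$\mathcal{O}^n \to \mathcal{O}^r$.
Suppose that $Q$ has no non-trivial zero.
Since $\mathcal{O}^n \setminus \varpi \mathcal{O}^n$ is compact,
there is an integer $b \geq 0$ such that
$Q(x) \notin \varpi^{2b} \mathcal{O}^r$
for every $x$ in this set.
By homogeneity, we have
\[
 Q^{-1}(\varpi^{2N} \mathcal{O}^r) \subset \varpi^{N-b} \mathcal{O}^n
\]
for $N \geq b$.
The left hand side contains $0$.
Hence Theorem \ref{density} gives
\[
 q^{-2Nre_r} \leq q^{-n(N-b)}.
\]
Letting $N$ tend to infinity, we obtain
$n \leq 2re_r=144rm+58r$.
This contradicts the assumption on $n$.
\end{proof}

\end{document}
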